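\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\xx}{\mathbf{x}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\qq}{\mathbf{q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sw}{\mathrm{SW}}
\newcommand{\rev}{\mathrm{Rev}}
\DeclareMathOperator*{\argmax}{arg\,max}

\title{Optimal online social welfare from revealed preferences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A seller holds $k$ units of each of $n$ goods and posts prices to $m$ consumers, who arrive in random order. She observes only what they buy, that is, their \emph{revealed preferences}. We determine how much social welfare she must lose. For submodular and, more generally, XOS valuations whose scale is known up to a factor polynomial in $n$, the optimal loss is a
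\[
\Theta\left(\min\left\{1,\ \frac{1}{\sqrt k}+\frac{\log\log n}{k}\right\}\right)
\]
fraction of the maximum social welfare. Hence a supply of $\Theta(1/\epsilon^2+(\log\log n)/\epsilon)$ is necessary and sufficient to lose only a small fraction $\epsilon$. Earlier guarantees for pricing algorithms require a supply of order $(\log n)/\epsilon^2$. Once $k\ge(\log\log n)^2$, our bound has the optimal order for the $k$-choice secretary problem, in which there is one good and all values are observed.
The algorithm prices each good at its own revenue so far, multiplied by a fixed function of its backlog of sales. It also handles divisible goods, bounded complementarities, and separable convex production costs. Finally, it gives a universally truthful $(1-\epsilon)$-approximation for XOS combinatorial auctions with the same supply, using one query per consumer and no prior information.
\end{abstract}

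\section{Introduction}

A seller who posts prices learns which bundle each consumer takes, but never what that bundle is worth. \citet{JMT18} showed that this feedback is enough to approach the maximum social welfare when consumers arrive in random order. Their error is additive. It grows with the number of consumers, the number of goods, and a Lipschitz constant that must be known in advance. Such a bound says little when goods are scarce, or when different goods have values on very different scales.

The usual goal in online allocation is a multiplicative guarantee that depends on the supply. The best guarantees of this kind come from algorithms that read the valuations and solve a linear program at every arrival \citep{KRTV18}. Algorithms based on prices are simpler and truthful, but their guarantees require a supply logarithmic in the number of goods \citep{AD15,GM16}.

In this paper, we find the exact order of the welfare lost by a seller who sees only purchases, for all valuations with bounded complementarity. The dependence on the number of goods turns out to be doubly logarithmic.

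\subsection{Our model, results, and techniques}

There are $m$ consumers and $n$ goods, with $k$ units of each good. A consumer takes at most one unit of each good, and goods may be divisible or indivisible. An adversary chooses the valuations $v_1,\dots,v_m$, and the consumers then arrive in uniformly random order. Before each arrival the seller posts prices $\pp$, and she observes a bundle
\[
\xx_i(\pp)\in\argmax_{\xx}\left(v_i(\xx)-\langle\pp,\xx\rangle\right).
\]
The social welfare $\sw$ is the total value of the purchased bundles. The benchmark $\sw^*$ is the maximum social welfare subject to the supply.

We measure complementarity by a parameter $d$, defined in Section~\ref{sec:prelim}. Additive, unit-demand, monotone submodular and XOS valuations have $d=1$. So do separable valuations of divisible goods. Any valuation on bundles of at most $d$ goods has parameter $d$.

\paragraph{Social welfare maximization.}
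For each good, our algorithm keeps two numbers. The first, $A$, is a small initial amount $\delta$ plus the revenue from the good so far. The second, $Q$, is the \emph{backlog}: it rises by one with each unit sold, and falls by one at each of $k$ evenly spaced times, if it is positive. The price of the good is
\begin{equation}\label{eq:rule}
A\cdot h_Q,\qquad\text{where}\qquad h_0=0,\quad h_{r+1}=h_r+h_r^{3/2}+k^{-3/2}.
\end{equation}

\begin{theorem}[Informal statement of Theorem~\ref{thm:main}]\label{thm:mainIntro}
Suppose that $\delta\le\sw^*/n$ and that no consumer pays more than $U\ge\delta$ per unit. Then the prices \eqref{eq:rule} obtain, in expectation, a
\[
1-O\left(d\left(\frac1{\sqrt k}+\frac{\log\log(4U/\delta)}{k}\right)\right)
\]
fraction of the maximum social welfare.
\end{theorem}

The algorithm needs neither $d$ nor $U$, and the bound does not depend on $m$. The number of goods enters only through the choice of $\delta$. If $\sw^*$ and $U$ are known to lie in a range of ratio $\mathrm{poly}(n)$, the second term is $O((\log\log n)/k)$.

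\citet{JMT18} and \citet{KRTV18} are the closest earlier works. $(i)$ The feedback and the arrival model are those of \citet{JMT18}. Their bound is $O(\lambda\sqrt{mn})$ for a $\lambda$-Lipschitz production cost, and it holds for all continuous valuations. Ours is multiplicative and respects a hard supply limit, but it deteriorates with $d$. $(ii)$ For packing programs whose columns have at most $d$ nonzero entries, \citet{KRTV18} lose an optimal $O(\sqrt{(1+\log d)/k})$ fraction, using the full description of every request. For constant $d$ and $k\ge(\log\log n)^2$, we match this order with prices and purchases alone. $(iii)$ For unrestricted valuations, a supply of $\Omega((\log n)/\epsilon^2)$ is necessary even with full information \citep{AWY14}. Some restriction on complementarity is therefore needed.

The usual analysis treats the price of a good as a dual variable and bounds its regret against a fixed price $q$. If the scale of $q$ is unknown, such regret bounds contain a factor $\sqrt{\log(q/\delta)}$ \citep{SM12}. We avoid this factor by using the fact that a consumer can skip an overpriced good. An excessive price then costs at most $q$, however high it is. This allows $h_r$ to grow doubly exponentially for large $r$. Multiplying by the revenue ensures that every large overshoot shrinks $\log(q/A)$ by a constant factor, so there are few of them. For small $r$, the same recursion takes the short steps needed for the rate $1/\sqrt k$.

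\paragraph{Truthful auctions and production costs.}
The scale $\delta$ can be learned from a small sample of consumers. This gives a mechanism with no assumption on the range of values.

\begin{theorem}[Informal statement of Theorem~\ref{thm:truthful}]
For XOS consumers and $k=\Omega(1/\epsilon^2+(\log\log n)/\epsilon)$, there is a universally truthful mechanism that obtains a $1-\epsilon$ fraction of the maximum social welfare in expectation. It asks each consumer a single value query or demand query.
\end{theorem}

To our knowledge, the best earlier supply bound for a truthful $(1-\epsilon)$-approximation with polynomially many queries was $O((\log n)/\epsilon^2)$, even for submodular consumers; see \citet{KRTV18}. Section~\ref{sec:apps} also extends Theorem~\ref{thm:mainIntro} to separable convex production costs.

\paragraph{Lower bounds.}
Both terms in Theorem~\ref{thm:mainIntro} are necessary.

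\begin{theorem}[Informal statement of Theorem~\ref{thm:lower}]
Even for additive valuations with $U=1$ and $\sw^*\ge1$, every pricing algorithm that sees only purchases loses an $\Omega(\min\{1,\,1/\sqrt k+(\log\log n)/k\})$ fraction of the maximum social welfare. If $k=o(\log\log n)$, its competitive ratio tends to zero.
\end{theorem}

The term $1/\sqrt k$ is the cost of deciding online, as in \citet{K05}. The term $(\log\log n)/k$ is the additional cost of seeing only purchases.

\subsection{Related work}

Optimization from revealed preferences was studied by \citet{RUW16}, \citet{RSUW17} and \citet{JMT18}. Dual prices for online allocation in random order were developed by \citet{DH09}, \citet{AWY14}, \citet{AD15} and \citet{GM16}; \citet{GSW25} give robust and single-sample versions. For a single good, \citet{K05} obtains the optimal ratio $1-\Theta(1/\sqrt k)$ when values are observed. \citet{KL03}, \citet{BBDS17} and \citet{BDKS15} study revenue when only acceptances and rejections are observed.

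For combinatorial auctions with one unit of each good, \citet{AS19} and \citet{AKS21} learn prices by searching over $O(\log n)$ scales for each good, and obtain truthful $\mathrm{poly}(\log\log n)$-approximations. \citet{RS26} give a truthful $(2+\epsilon)$-approximation for XOS buyers from $O(\log\log n)$ samples per buyer, and also treat the prior-free problem. Those guarantees do not approach $1$, and they use samples or trial auctions in which nothing is sold. In Theorem~\ref{thm:mainIntro}, every observation is an actual transaction.

Several of our ingredients are known. We split welfare into utility and revenue using supporting prices, as in \citet{FGL15}. The idea that an overpriced good costs only its supporting price, and the comparison with a market lacking one consumer, both appear in \citet{AKS21}. Pricing by queue length is classical \citep{N10}. Scaling decisions by accumulated wealth comes from coin betting \citep{OP16}, and doubly exponential step sizes are used by \citet{KL03}. The new parts are the rule \eqref{eq:rule}, its pathwise guarantee (Lemma~\ref{lem:path}), and an analysis of the random order that loses no logarithmic factor.

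\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$, and $z^+=\max\{z,0\}$. The notation $O(\cdot)$ hides only absolute constants.

\paragraph{Market model.}
Consumer $i$ has a compact consumption set $\mathcal C_i\subset[0,1]^n$ and a continuous valuation $v_i:\mathcal C_i\to\Real_+$ with $v_i(\mathbf 0)=0$. For $S\subset[n]$, let $\xx^{-S}$ be the bundle $\xx$ with the coordinates in $S$ set to zero. We assume that $\xx\in\mathcal C_i$ implies $\xx^{-S}\in\mathcal C_i$. Indivisible goods correspond to $\mathcal C_i=\{0,1\}^n$.

Prices lie in $[0,\infty]^n$, and an infinite price means that the good is not for sale. Each consumer breaks ties by an arbitrary rule fixed in advance. The seller knows $m$, $n$ and the integer $k\ge1$. The benchmark is
\[
\sw^*=\max\left\{\sum_{i=1}^m v_i(\xx_i)\ \middle|\ \xx_i\in\mathcal C_i,\ \sum_{i=1}^m\xx_i\le k\one\right\}.
\]

\paragraph{Supporting prices.}
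For $d\ge1$, a valuation $v$ is \emph{$d$-supported} if for every bundle $\xx$ there is $\qq\in\Real_+^n$ such that
\begin{equation}\label{eq:support}
\langle\qq,\xx\rangle\le d\cdot v(\xx)\qquad\text{and}\qquad v(\xx^{-S})\ge v(\xx)-\sum_{j\in S}q_jx_j\quad\text{for all }S\subset[n].
\end{equation}
A valuation that depends on at most $d$ goods is $d$-supported: take $q_jx_j=v(\xx)$ for each of these goods with $x_j>0$. The same choice works if every bundle in the consumption set contains at most $d$ goods. Sums and maxima of $d$-supported valuations are again $d$-supported.

In particular, XOS valuations are $1$-supported. These are the maxima of nonnegative additive functions, and they include all monotone submodular valuations. The MPH-$d$ valuations of \citet{FFIILS15} are $d$-supported, and every valuation is $n$-supported.

\paragraph{Range of values.}
A consumer is \emph{$U$-bounded} if she never buys a positive amount of a good whose price exceeds $U$. This holds if her valuation is $U$-Lipschitz in each coordinate. It also holds if the goods are indivisible and her valuation is at most $U$.

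\paragraph{Arrival times.}
The seller draws $m$ independent uniform points of $[0,k)$, sorts them, and assigns them to the consumers in their order of arrival. Since the order is uniformly random, the resulting times $\tau_1,\dots,\tau_m$ of the consumers are independent and uniform on $[0,k)$. For $s=1,\dots,k$, we call $[s-1,s)$ \emph{period} $s$.

\section{Online social welfare maximization}\label{sec:online}

\paragraph{Problem description.}
The seller chooses each price vector using only the earlier purchases. She must honor every purchase and may not exceed the supply. The expectation of $\sw$ is over the arrival order and her own randomness.

\subsection{Algorithm and analysis}

Algorithm~\ref{alg:main} implements the rule \eqref{eq:rule}. A fractional purchase is rounded at random in the seller's records. For indivisible goods, a \emph{tick} is simply a sale.

\begin{algorithm}
\caption{Pricing by Revenue and Backlog, with parameter $\delta>0$}
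\label{alg:main}
\begin{algorithmic}
\STATE $A_j\leftarrow\delta$ and $Q_j\leftarrow0$ for every good $j$.
\FOR{$s=1$ \TO $k$}
  \FOR{each consumer arriving in period $s$}
    \STATE Post $p_j=A_jh_{Q_j}$ if at least one unit of good $j$ remains, and $p_j=\infty$ otherwise.
    \STATE Observe the purchased bundle $\xx$.
    \STATE For each $j$, with probability $x_j$, record a tick: $A_j\leftarrow A_j+p_j$ and $Q_j\leftarrow Q_j+1$.
  \ENDFOR
  \STATE $Q_j\leftarrow(Q_j-1)^+$ for every good $j$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
Suppose that all valuations are $d$-supported, and that for some $U\ge\delta$ all but at most $B$ consumers are $U$-bounded. Let
\[
\Lambda=\sqrt k+\log\log(4U/\delta)+B.
\]
Then Algorithm~\ref{alg:main} never exceeds the supply, and
\[
\E[\sw]\ge\left(1-O\left(\frac{d\Lambda}{k}\right)\right)\sw^*-\frac{2n\delta}{\sqrt k}.
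\]
\end{theorem}

The supply is respected because a good is offered only while a full unit remains. The welfare bound uses three lemmas. In them we fix one good and omit its index. The first and third are proved in Appendix~\ref{app:online}.

\begin{lemma}\label{lem:backlog}
There is an integer $R=O(\Lambda)$, depending only on $k$, $U/\delta$ and $B$, such that the backlog never exceeds $R$.
\end{lemma}

We may assume that $R\le k$, since otherwise the theorem is trivial. The number of ticks by the end of period $s$ equals the backlog plus the number of earlier decrements. It is therefore at most $s-1+R$, and there are at most $2k$ ticks in total.

Call $Ah_Q$ the \emph{nominal price}. It equals the posted price unless the good has been withdrawn, and it does not decrease within a period. Let $P_s$ be the nominal price at the end of period $s$, just before the decrement. For a tick, with $A$ and $Q$ taken just before it, define
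\[
p=Ah_Q\qquad\text{and}\qquad\hat p=p+Ak^{-3/2}.
\]
The next lemma is the main step. It compares the prices that are posted with the prices that are paid, and it involves no randomness.

\begin{lemma}\label{lem:path}
In every run and for every $q\ge0$,
\[
\sum_{s=1}^k\min\{q,P_s\}\le\sum_{\mathrm{ticks}}\min\{q,\hat p\}+O(\Lambda)\,q.
\]
\end{lemma}

\begin{proof}
If period $s$ ends with zero backlog, then $P_s=0$. Otherwise it ends with a decrement from $r+1$ to $r$, for some $0\le r<R$. Match the period to the latest tick that raised the backlog from $r$ to $r+1$. Distinct periods are matched to distinct ticks.

Let $A$ be the recorded revenue just before that tick, and $\bar A$ its value at the end of the period. Then
\[
\min\{q,P_s\}=\min\{q,Ah_{r+1}\}+\left(\min\{q,\bar Ah_{r+1}\}-\min\{q,Ah_{r+1}\}\right).
\]
For fixed $r$, the time intervals between matched ticks and decrements are disjoint, and the recorded revenue never decreases. The terms in parentheses therefore sum to at most $q$ for each $r$, and to at most $Rq$ in total.

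Write $h=h_r$. The recursion \eqref{eq:rule} gives $Ah_{r+1}=\hat p+Ah^{3/2}$. Hence $\min\{q,Ah_{r+1}\}\le\min\{q,\hat p\}+e$, where
\[
e=\begin{cases}\min\{q,Ah^{3/2}\}&\text{if }p<q,\\ 0&\text{if }p\ge q.\end{cases}
\]
It remains to show that the sum of $e$ over the ticks with $p<q$ is $O(\Lambda)q$. Let $A'=A+p=A(1+h)$ be the recorded revenue after the tick. There are four cases.

\emph{Case 1: $h\le1/k$.} Here $e\le p\sqrt h\le q/\sqrt k$. There are at most $2k$ ticks, so this case contributes at most $2\sqrt k\,q$.

\emph{Case 2: $1/k<h\le1$.} Here $A=p/h<kq$ and $A'\le2A<2kq$. Moreover,
\[
e\le p\sqrt{p/A}\le\sqrt q\cdot\frac{A'-A}{\sqrt A}\le3\sqrt q\left(\sqrt{A'}-\sqrt A\right).
\]
The intervals $[A,A')$ are disjoint, so this case contributes at most $3\sqrt q\sqrt{2kq}\le5\sqrt k\,q$.

\emph{Case 3: $h>1$ and $p>U$.} The buyer is not $U$-bounded, and each consumer causes at most one tick. This case contributes at most $Bq$.

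\emph{Case 4: $h>1$ and $p\le U$.} Let $q'=\min\{q,U^{3/2}\delta^{-1/2}\}$. Then $A<p\le q'$. Also $e\le q'$, because $Ah^{3/2}=p^{3/2}A^{-1/2}\le U^{3/2}\delta^{-1/2}$. Each tick in this case at least doubles $A$.

If $h\le(q'/A)^{1/3}$, then $e\le\sqrt{q'A}$. The corresponding values of $A$ are below $q'$ and at least double from one to the next. These terms sum to at most $q'/(1-2^{-1/2})\le4q$.

If $h>(q'/A)^{1/3}$, then the tick replaces $y=\log(q'/A)>0$ by a number at most $\min\{y-1,2y/3\}$. The quantity $y$ never increases, and initially it is at most $\frac32\log(U/\delta)$. There are therefore $O(\log\log(4U/\delta))$ such ticks, each contributing at most $q$.
\end{proof}

The last lemma controls the consumers who have not yet arrived. Its bound is proportional to $\kappa$ rather than $\sqrt\kappa$. This matters when a few consumers hold most of the value.

\begin{lemma}\label{lem:sample}
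Let $w_1,\dots,w_m\in[0,1]$ have sum $\kappa\le k$, and let $\sigma\in\{1,\dots,k-1\}$. Then $K=\frac{k}{k-\sigma}\sum_iw_i\one[\tau_i\ge\sigma]$ satisfies
\[
\E\left[(K-k)^+\right]\le\kappa\sqrt{\frac{2}{k-\sigma}}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\xx_1^*,\dots,\xx_m^*$ attain $\sw^*$, and let $\qq_i$ satisfy \eqref{eq:support} for $v_i$ and $\xx_i^*$. Let $\pp^i$ be the prices posted to consumer $i$. She could buy $\xx_i^*$ without the goods $j$ for which $p^i_j>q_{ij}$. By \eqref{eq:support}, her utility is therefore at least
\[
v_i(\xx_i^*)-\sum_jx^*_{ij}\min\{q_{ij},p^i_j\}.
\]
Social welfare is total utility plus total revenue. Writing $\rev_j$ for the revenue from good $j$, we get
\begin{equation}\label{eq:split}
\sw\ge\sw^*-\sum_j(L_j-\rev_j),\qquad\text{where }L_j=\sum_ix^*_{ij}\min\{q_{ij},p^i_j\}.
\end{equation}
Fix a good $j$ and omit its index. Let $w_i=x^*_{ij}$, $q_i=q_{ij}$ and $V=\sum_iw_iq_i$. Then $w_i\in[0,1]$ and $\sum_iw_i\le k$. We will prove that
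\begin{equation}\label{eq:pergood}
\E[L]\le\left(1+\frac2{\sqrt k}\right)\E[\rev]+O\left(\frac\Lambda k\right)V+\frac{2\delta}{\sqrt k}.
\end{equation}

\emph{Removing one consumer.} Let $\E^i$ denote expectation for the run in which consumer $i$ is absent, with all other arrival times and coins unchanged. This run is independent of $\tau_i$, and it agrees with the actual run before time $\tau_i$. Lemmas~\ref{lem:backlog} and~\ref{lem:path} apply to it.

In this run, let $N$ be the number of periods at whose end the good is withdrawn. If $\tau_i$ falls in any other period $s$, then $p^i\le P_s$. Hence
\begin{equation}\label{eq:loo}
\E\left[\min\{q_i,p^i\}\right]\le\frac1k\,\E^i\left[\sum_{s=1}^k\min\{q_i,P_s\}+Nq_i\right].
\end{equation}
The quantity sold minus the number of ticks is a martingale over the arrivals. A purchase of size $x$ has conditional variance $x(1-x)\le x$, so the total variance is at most $k$. Let $M\ge0$ be the maximum of this martingale. Doob's inequality gives $\E^i[M]\le2\sqrt k$. If the good is withdrawn at the end of period $s$, then more than $k-1$ units have been sold, so $k-1<s-1+R+M$. Thus $N\le R+M+1$ and $\E^i[N]=O(\Lambda)$. By \eqref{eq:loo} and Lemma~\ref{lem:path},
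\begin{equation}\label{eq:loo2}
\E[L]\le\frac1k\sum_iw_i\,\E^i\left[\sum_{\mathrm{ticks}}\min\{q_i,\hat p\}\right]+O\left(\frac\Lambda k\right)V.
\end{equation}

\emph{Returning to the actual run.} If a tick in period $s$ raises the backlog to $r$, give it the \emph{due date} $\sigma=s+r-1$. The period index plus the backlog never decreases, and each tick increases it by one. Distinct ticks therefore have distinct due dates. Since $s\le\sigma\le k+R-1$, every tick occurs before its due date, and at most $R$ ticks have $\sigma\ge k$. Those ticks contribute at most $RV/k$ to \eqref{eq:loo2}.

For $1\le\sigma<k$, let $\hat p_\sigma$ be the value of $\hat p$ for the tick with due date $\sigma$, or zero if there is no such tick. It is determined by the run before time $\sigma$. On the event $\tau_i\ge\sigma$, which has probability $(k-\sigma)/k$, the two runs agree before that time. Hence
\[
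\E^i\left[\min\{q_i,\hat p_\sigma\}\right]=\frac k{k-\sigma}\,\E\left[\min\{q_i,\hat p_\sigma\}\,\one[\tau_i\ge\sigma]\right].
\]
For $\theta\ge0$, define
\[
K_\sigma(\theta)=\frac k{k-\sigma}\sum_{i:\,q_i>\theta}w_i\one[\tau_i\ge\sigma].
\]
Apply Lemma~\ref{lem:sample} to the weights $w_i\one[q_i>\theta]$, and use $\int_0^\infty\sum_{i:\,q_i>\theta}w_i\,d\theta=V$. This gives
\begin{align*}
\sum_iw_i\,\E^i\left[\min\{q_i,\hat p_\sigma\}\right]
&=\E\left[\int_0^{\hat p_\sigma}K_\sigma(\theta)\,d\theta\right]\\
&\le k\,\E[\hat p_\sigma]+\int_0^\infty\E\left[(K_\sigma(\theta)-k)^+\right]d\theta
\le k\,\E[\hat p_\sigma]+V\sqrt{\frac2{k-\sigma}}.
\end{align*}
The last terms sum over $\sigma$ to at most $3\sqrt k\,V$. So \eqref{eq:loo2} becomes
\[
\E[L]\le\E\left[\sum_{\mathrm{ticks}}\hat p\right]+O\left(\frac\Lambda k\right)V,
\]
where the ticks now belong to the actual run.

Let $A_{\mathrm{end}}$ be the final recorded revenue. There are at most $2k$ ticks, so
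\[
\sum_{\mathrm{ticks}}\hat p\le(A_{\mathrm{end}}-\delta)+\frac{2A_{\mathrm{end}}}{\sqrt k}.
\]
The rounding is unbiased, so $\E[A_{\mathrm{end}}]=\delta+\E[\rev]$. This proves \eqref{eq:pergood}.

\emph{Summing over goods.} By \eqref{eq:support}, the values $V$ of the $n$ goods sum to at most $d\cdot\sw^*$. Utilities are nonnegative, so $\sum_j\rev_j\le\sw$. Then \eqref{eq:split} and \eqref{eq:pergood} give
\[
\left(1+\frac2{\sqrt k}\right)\E[\sw]\ge\left(1-O\left(\frac{d\Lambda}k\right)\right)\sw^*-\frac{2n\delta}{\sqrt k}.
\]
The theorem follows because $d\Lambda\ge\sqrt k$.
\end{proof}

\begin{remark}
The proof uses the randomness of $\tau_i$ only when $\xx_i^*\ne\mathbf 0$. Suppose that an unknown subset of the consumers has independent uniform arrival times, while the others arrive at arbitrary times fixed in advance, as in the Byzantine secretary model of \citet{BGSZ20}. The same bound then holds against the maximum social welfare of that subset.
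\end{remark}

\section{Truthful auctions and production costs}\label{sec:apps}

\paragraph{Truthful auctions.}
Suppose that the goods are indivisible and the valuations are monotone. A \emph{demand query} asks for a utility-maximizing bundle at given prices, and a \emph{value query} asks for the value of a given bundle. A randomized mechanism is \emph{universally truthful} if answering truthfully is a dominant strategy for every outcome of its coins.

\begin{theorem}\label{thm:truthful}
There is a universally truthful mechanism that makes one value or demand query per consumer and, for all monotone $d$-supported valuations, satisfies
\[
\E[\sw]\ge\left(1-O\left(d\left(\frac1{\sqrt k}+\frac{\log\log(4n)}k\right)\right)\right)\sw^*.
\]
It needs no information about the valuations, and it can be run online in the random permutation model.
\end{theorem}

\begin{proof}
Order the consumers at random. Draw a binomial number with parameters $m$ and $1/\sqrt k$, and let that many initial consumers form a sample. Each consumer is then sampled independently with probability $1/\sqrt k$. Sampled consumers report $v_i(\one)$, receive nothing and pay nothing. Let $U$ be the largest report, or zero if there is none.

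If $U>0$, run Algorithm~\ref{alg:main} on the remaining consumers with $\delta=U/n$. If $U=0$, offer the goods at price zero while supplies last, and let a consumer with zero valuation take nothing. Every consumer either receives nothing or chooses at prices that she cannot influence. The mechanism is therefore universally truthful.

Let $B$ be the number of consumers with $v_i(\one)>U$. All other consumers are $U$-bounded. If $B\ge b$, then the $b$ consumers with the largest values $v_i(\one)$ are all unsampled, where ties are ordered in a fixed way. Hence $\E[B]\le\sum_{b\ge1}(1-1/\sqrt k)^b\le\sqrt k$.

Let $W\le\sw^*$ be the maximum social welfare of the unsampled consumers. Then $\E[W]\ge(1-1/\sqrt k)\sw^*$, and also $U\le\sw^*$. Given the sample, the other consumers arrive in uniformly random order. If $U>0$, Theorem~\ref{thm:main} gives
\[
\E[\sw\mid\text{sample}]\ge W-O\left(d\cdot\frac{\sqrt k+\log\log(4n)+B}{k}\right)\sw^*.
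\]
This also holds if $U=0$. In that case it is trivial when $B>k$, and when $B\le k$ every consumer with nonzero valuation finds all goods available for free. Taking expectations over the sample completes the proof.
\end{proof}

\paragraph{Production costs.}
Now suppose that producing $\mathbf y\le k\one$ costs $c(\mathbf y)=\sum_jc_j(y_j)$. Each $c_j:[0,k]\to\Real_+$ is known, convex, non-decreasing and $U$-Lipschitz, with $c_j(0)=0$. Let $\sw_c$ be the total value minus the production cost, and $\sw_c^*$ its maximum. Taking $k=m$ removes the supply limit.

\begin{theorem}\label{thm:cost}
Under the assumptions of Theorem~\ref{thm:main}, there is a pricing algorithm that sees only purchases and satisfies
\[
\E[\sw_c]\ge\sw_c^*-O\left(\frac{d\Lambda}k\right)\left(\sw_c^*+c(k\one)\right)-\frac{2n\delta}{\sqrt k}.
\]
\end{theorem}

\begin{proof}
For each good $j$ and each $r\in[k]$, the seller simulates a dummy consumer with an independent uniform arrival time. This dummy can take an amount $z\in[0,1]$ of good $j$ only, and values it at $c_j(r)-c_j(r-z)$. Dummies are $1$-supported and $U$-bounded. Run Algorithm~\ref{alg:main} on the enlarged market, and produce only what the real consumers buy.

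Suppose that the dummies take $Y$ units of good $j$ in total. Their total value is the integral of $c_j'$ over a subset of $[0,k]$ of measure $Y$. By convexity it is at most $c_j(k)-c_j(k-Y)$, and this value can be attained. The real consumers take at most $k-Y$ units. Hence every allocation in the enlarged market has welfare at most $\sw_c+c(k\one)$, and the maximum welfare of that market equals $\sw_c^*+c(k\one)$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\section{Lower bounds}\label{sec:lower}

Consider instances with indivisible goods and additive valuations, in which each value for a single good lies in $[0,1]$ and $\sw^*\ge1$. A consumer buys a good exactly when its price is at most her value for it. Let $\rho(n,k)$ be the supremum of the ratios $\E[\sw]/\sw^*$ that a randomized pricing algorithm, seeing only purchases, can guarantee on all these instances. With $\delta=1/n$, $U=1$ and $B=0$, Theorem~\ref{thm:main} gives
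\[
\rho(n,k)\ge1-O\left(\frac1{\sqrt k}+\frac{\log\log(4n)}k\right).
\]

\begin{theorem}\label{thm:lower}
There are constants $\gamma>0$ and $n_0$ such that, for all $n\ge n_0$ and $k\ge1$,
\[
\rho(n,k)\le1-\gamma\min\left\{1,\ \frac1{\sqrt k}+\frac{\log\log n}k\right\}
\qquad\text{and}\qquad
\rho(n,k)\le17(\log n)^{-1/(2k+2)}.
\]
\end{theorem}

\begin{proof}
It suffices to give distributions over instances on which $\E[\sw]/\E[\sw^*]$ is small.

Fix an integer $D\ge2$, and let $m=Dk$ and $H=\lfloor\log n/(4\log D)\rfloor$. For each \emph{level} $\ell\in\{0,\dots,H-1\}$, let $z_\ell=D^{-2\ell}$. The \emph{windows} $[z_\ell/D,z_\ell]$ are disjoint. Independently for each good, draw a level $\ell$ with probability $\pi_\ell$ proportional to $1/z_\ell$, and a uniformly random set of $k$ \emph{high} consumers. High consumers value the good at $z_\ell$, and the other, \emph{low}, consumers value it at $z_\ell/D$.

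The optimal welfare from a good of level $\ell$ is $kz_\ell\ge k/\sqrt n$, so $\sw^*\ge1$. Since $\pi_\ell z_\ell$ does not depend on $\ell$, all levels contribute equally to $\E[\sw^*]$.

Fix one good. Condition on the seller's coins, the arrival order, and all values for the other goods. The price of the fixed good is now a deterministic function of its earlier sales, so the seller's strategy is a binary decision tree. Given $T\le m$, call a level \emph{missed} if no node in the first $T$ steps of this tree has a price in its window. Each price lies in at most one window.

At a missed level, high and low consumers make the same decision in each of the first $T$ steps. The set of those steps at which the good is sold is therefore determined by the level. It is independent of which consumers are high, and each arrival is high with probability $1/D$.

\emph{The term $(\log\log n)/k$.} Take $D=2$ and $T=\min\{2k,\lfloor\log H\rfloor-1\}$. The first $T$ steps have fewer than $2^T\le H/2$ nodes, so at least half of the levels are missed.

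Let $a$ be the number of low consumers who get the good, and $b$ the number of high consumers who do not. The supply limit gives $a\le b$, so the welfare lost on this good is
\[
z_\ell(b-a/2)\ge z_\ell(a+b)/4.
\]
At a missed level, each of the first $T$ steps adds one to $a+b$ with probability $1/2$. The expected loss is then at least $z_\ell T/8$, out of $kz_\ell$. Averaging over levels and summing over goods gives
\begin{equation}\label{eq:lowerA}
1-\rho(n,k)\ge\frac T{16k}\ge\frac1{32}\min\left\{1,\frac{\log\log n}k\right\}
\end{equation}
for large $n$.

\emph{The term $1/\sqrt k$.} Lemma~\ref{lem:sqrt} in Appendix~\ref{app:lower} gives $1-\rho(n,k)=\Omega(1/\sqrt k)$ when $k$ exceeds an absolute constant. For smaller $k$, this already follows from \eqref{eq:lowerA}. The first inequality of the theorem follows.

\emph{Small supply.} Take $D=\lfloor(\log n)^{1/(2k+2)}/e\rfloor$ and $T=m$. If $D<2$, the second inequality is trivial, so assume $D\ge2$. The good can be offered only at nodes reached after fewer than $k$ sales. The number of these nodes is at most
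\[
\sum_{t<m}\sum_{i<k}\binom ti=\sum_{i=1}^k\binom mi\le(eD)^k\le\frac{\sqrt{\log n}}D\le\frac HD
\]
for large $n$. So all but a $1/D$ fraction of the levels are missed. At a missed level, each of the at most $k$ sales has expected value at most $2z_\ell/D$. Therefore $\rho(n,k)\le3/D\le17(\log n)^{-1/(2k+2)}$.
\end{proof}

\begin{remark}
In the distribution above, the seller may know the prior, and $\sw^*$ has variance at most $\E[\sw^*]^2/\sqrt n$. She therefore knows the overall scale of the market accurately. The loss comes from having to find the scale of each individual good.
\end{remark}

\section{Conclusion and open problems}

For valuations with bounded complementarity, revealed preferences are enough to reach the optimal online rate $1-O(1/\sqrt k)$, up to a further loss of $O((\log\log n)/k)$. This further loss is unavoidable, and a constant competitive ratio is possible exactly when $k=\Omega(\log\log n)$.

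Our bound is tight only for constant $d$. It grows linearly in $d$, so for strong complementarities the earlier bounds with supply $O((\log n)/\epsilon^2)$ remain better. It would be interesting to find the right dependence on $d$, and to treat subadditive valuations, which need not be $O(1)$-supported. We also do not know a multiplicative analogue of Theorem~\ref{thm:main} for non-separable convex costs, or the exact competitive ratio when $k=o(\log\log n)$.

\appendix

\section{Omitted proofs from Section~\ref{sec:online}}\label{app:online}

\begin{proof}[Proof of Lemma~\ref{lem:backlog}]
Every step of the recursion \eqref{eq:rule} adds at least $k^{-3/2}$. So $h_r\ge1/k$ after $\lceil\sqrt k\rceil$ steps.

For an integer $l\ge0$, a step starting in $[2^l/k,2^{l+1}/k)$ adds at least $(2^l/k)^{3/2}$. The sequence therefore leaves this interval within $\lceil\sqrt{k/2^l}\rceil$ steps. Summing over the $l$ with $2^l<4k$ shows that $h_r\ge4$ after $O(\sqrt k+\log(4k))=O(\sqrt k)$ steps.

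From then on, $\log h_{r+1}\ge\frac32\log h_r$. Hence $h_{r_0}>U/\delta$ for some $r_0=O(\sqrt k+\log\log(4U/\delta))$.

Since $A\ge\delta$, a tick made at backlog $r_0$ or more has price greater than $U$. Its buyer is not $U$-bounded, so there are at most $B$ such ticks. The backlog therefore never exceeds $R=r_0+B$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
The variable $K$ has mean $\kappa$. Since the arrival times are independent and $w_i^2\le w_i$,
\[
\operatorname{Var}(K)=\frac\sigma{k-\sigma}\sum_iw_i^2\le\frac{\kappa k}{k-\sigma}.
\]
If $\kappa\ge k/2$, then
\[
\E\left[(K-k)^+\right]\le\E|K-\kappa|\le\sqrt{\frac{\kappa k}{k-\sigma}}\le\kappa\sqrt{\frac2{k-\sigma}}.
\]
If $\kappa<k/2$, apply $(z-a)^+\le z^2/(4a)$ with $z=K-\kappa$ and $a=k-\kappa>k/2$. This gives
\[
\E\left[(K-k)^+\right]\le\frac{\operatorname{Var}(K)}{2k}\le\frac\kappa{2(k-\sigma)}\le\kappa\sqrt{\frac2{k-\sigma}}.\qedhere
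\]
\end{proof}

\section{Omitted proofs from Section~\ref{sec:lower}}\label{app:lower}

The following bound is due to \citet{K05} for unrestricted values. We include a proof for the class of instances that defines $\rho(n,k)$. It holds even if the seller sees each value before setting prices.

\begin{lemma}\label{lem:sqrt}
For $n\ge2$ and all sufficiently large $k$, we have $1-\rho(n,k)=\Omega(1/\sqrt k)$.
\end{lemma}

\begin{proof}
Take $m=2k$. Independently, each consumer values the first good at $1$ with probability $1/2$, at $1/2$ with probability $1/\sqrt k$, and at $0$ otherwise. Everyone values the second good at $1/k$ and all other goods at $0$. Then $1\le\sw^*\le k+1$. The values remain independent and identically distributed under a random order.

Among the first $k$ consumers, let $X$ have value $1$ and let $Y$ have value $1/2$ for the first good. For large $k$, Chebyshev's inequality shows that with probability at least $1/2$,
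\[
|X-k/2|\le\sqrt k\qquad\text{and}\qquad\sqrt k/2\le Y\le2\sqrt k.
\]
Condition on such a first half, and on the seller's decisions in it.

By the central limit theorem for the second half, each of the following events has conditional probability at least an absolute constant $\beta>0$: at least $k$ consumers in total have value $1$; at most $k$ consumers in total have positive value. In the first event, each of the $Y$ consumers who received the good causes a loss of $1/2$. In the second, each of the $Y$ consumers who did not receive it causes a loss of $1/2$. The conditional expected loss is therefore at least $\beta Y/2\ge\beta\sqrt k/4$, which proves the lemma.
\end{proof}

\end{document}
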